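# A sublinear proximity bound for integer programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cook, Gerards, Schrijver and Tardos proved in 1986 that an optimal solution of an integer program lies within distance (dimension) × (largest subdeterminant) of an optimal solution of its linear relaxation. Aliev, Henk and Oertel asked whether this is optimal for integral right-hand sides. We show that for programs in standard form it is not, by a power of the dimension. With $m$ equations, $n$ variables and largest minor $\Delta$, the $\ell_\infty$-distance is $O(\min\{n,m+\log\Delta\}^{32/33}\Delta)$. The additive integrality gap for an objective $w$ is $O(m^{0.97}\Delta\|w\|_1)$. For arbitrary systems of $r$ inequalities we obtain the factor $r^{32/33}$.

## 1. Introduction

Let $A\in\mathbb Z^{r\times d}$ have rank $d$, and let $\Delta_k(A)$ be its largest absolute $k\times k$ minor. For a linear form $\ell$ on $\mathbb R^d$ put
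$$\Delta^\ell(A)=\max_{|I|=d-1}\Big|\det\begin{pmatrix}\ell\\ A_I\end{pmatrix}\Big|,$$
where $A_I$ consists of the rows indexed by $I$. Throughout, $C$ denotes an absolute constant.

### Previous results

Cook, Gerards, Schrijver and Tardos [CGST] proved the proximity bound $d\,\Delta_{d-1}(A)$ for programs with constraints $Ax\le b$. It is tight for fractional $b$. Aliev, Henk and Oertel [AHO] asked whether it remains optimal for integral $b$, in particular for the standard form
$$\max\{w\cdot x:\ Mx=b,\ x\ge0\},\qquad M\in\mathbb Z^{m\times n}\text{ of rank }m,\quad b\in\mathbb Z^m,\quad \Delta=\Delta_m(M).\tag{S}$$
For knapsacks ($m=1$) they bounded the integrality gap by $(\Delta-1)\|w\|_1$. Paat, Weismantel and Weltge [PWW] conjectured that proximity is bounded independently of the dimension.

The best known results are as follows.

- Celaya, Kuhlmann, Paat and Weismantel [CKPW] proved $|\ell(x^*-z^*)|<\frac{4d+2}{9}\Delta^\ell(A)$ for an optimal vertex $x^*$ and a suitable integer optimum $z^*$.
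- For (S), combining such bounds with sparsity, as in [LPSX], gives $\ell_\infty$-proximity $O((m+\log\Delta)\Delta)$.
- The method of Eisenbrand and Weismantel [EW] gives $m(2m+1)^m\Delta$ (see [KX]). Aliev, Averkov, Jones and Oertel [AAJO] give $\sqrt{\det MM^{\mathsf T}}-1$. Both can exceed $\Delta$ by a factor exponential in $m$.
- Dimension-free bounds are known in special cases, such as corner polyhedra and matrices with maximal minors in $\{0,\pm k,\pm2k\}$ (see [CKPW]). Kuhlmann and Xu [KX] recently proved the sharp bound $\Delta-1$ for $m=2$.

To my knowledge, every previous general bound in terms of the largest minor is at least linear in the dimension, even when that minor is a fixed large constant.

### New results

We assume that objectives are rational and that the integer program is feasible and bounded.

**Theorem 1.** Let $b\in\mathbb Z^r$ and let $x^*$ be an optimal vertex of $\max\{w\cdot x:Ax\le b\}$. There is an optimal integer solution $z^*$ such that
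$$|\ell(x^*-z^*)|\le C\,r^{32/33}\,\Delta^\ell(A)\quad\text{for every linear form }\ell .$$
In particular $\|x^*-z^*\|_\infty\le C r^{32/33}\Delta_{d-1}(A)$.

**Theorem 2.** Let $x^*$ be an optimal vertex of (S).

(a) Some optimal integer solution $z^*$ satisfies
$$\|x^*-z^*\|_\infty\le C\min\{n,\ m+\log\Delta\}^{32/33}\,\Delta.$$
The bound $Cn^{32/33}\Delta$ also holds if the variables have integral upper bounds.

(b) The additive integrality gap of (S) is at most $C\,m^{0.97}\,\Delta\,\|w\|_1$.

Both theorems follow from the next one.

**Theorem 3.** Let $y\in\mathbb R^d$ satisfy $Ay\ge0$ and $\ell(y)>Cr^{32/33}\Delta^\ell(A)$. Then there is $g\in\mathbb Z^d$ with
$$0\le Ag\le\lceil Ay\rceil\qquad\text{and}\qquad \ell(g)>0 .$$

**Corollary 4.** (a) Every Graver basis element of $M$ has $\ell_\infty$-norm at most $Cn^{32/33}\Delta$.

(b) If $b$ is integral and the nonempty polyhedron $\{x:Ax\le b\}$ has no integer point, then its width along some row of $A$ is at most $Cr^{32/33}\Delta_d(A)$.

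These results do not prove the conjecture of [PWW]. Theorem 1 improves on [CKPW] when $r=o(d^{33/32})$, and gives nothing new for systems with many more inequalities than variables. The constants are large and the exponent is not optimised.

### Outline of the proof

As in [CGST], we write $y$ as a combination of circuits. We then show that after ignoring the rows in the supports of a few circuits, which we call a *core*, every other circuit splits into $q$ almost equal lattice vectors. The splitting makes errors on the rows of the core.

On core rows that few circuits use, we cancel these errors with a sunflower of sets having nearly equal sums. Sunflowers of equal subset sums go back to Erdős and Sárközy [ErS]. On core rows that many circuits use, the errors are absorbed by a second lattice vector built from a different core.

A *sunflower with $q$ petals* is a family of $q$ distinct sets whose pairwise intersections all coincide. We use the following refinement of the theorem of Alweiss, Lovett, Wu and Zhang [ALWZ].

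**Sunflower theorem** [BCW, Theorem 1]. There is a constant $C_0\ge4$ such that, for all $q,s\ge2$, every family of at least $(C_0q\log s)^s$ distinct $s$-element sets contains a sunflower with $q$ petals.

## 2. Two determinant lemmas

Identify $x\in\mathbb R^d$ with $Ax$. We thus work with the lattice $\Lambda=A\mathbb Z^d\subseteq\mathbb Z^r$ and its span $W$, and we call the coordinates $i\in[r]$ *rows*. Scale $\ell\ne0$ so that $\Delta^\ell(A)=1$. Then for every basis $b_1,\dots,b_d$ of $\Lambda$ and every set $I$ of $d-1$ rows,
$$\Big|\det\begin{pmatrix}\ell(b_1)&\cdots&\ell(b_d)\\ (b_1)_I&\cdots&(b_d)_I\end{pmatrix}\Big|\le1.\tag{1}$$

A *circuit* is a primitive vector of $\Lambda$ with minimal nonempty support. The rows outside its support have rank $d-1$. By Carathéodory's theorem, every $y\in W$ is a positive combination of at most $d$ circuits whose nonzero entries have the same signs as the corresponding entries of $y$.

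Given a circuit $c$ with $\ell(c)>0$, we *project along $c$* by writing
$$x=\bar x+\tau(x)c,\qquad \tau(x)=\ell(x)/\ell(c).$$
Then $\ell(\bar x)=0$, and $\bar x_i=x_i$ for $i\notin\operatorname{supp}c$. The image $\bar\Lambda$ is a lattice of rank $d-1$ spanning $\bar W$. Let $G$ be an $r\times(d-1)$ basis matrix of $\bar\Lambda$.

**Lemma 5.** The rows of $G$ outside $\operatorname{supp}c$ are integral and have rank $d-1$. All maximal minors of $G$ have absolute value at most $1/\ell(c)$. In particular $\ell(c)\le1$. If $G_I$ is square and nonsingular, then all minors of $GG_I^{-1}$, of every size, have absolute value at most $1/(\ell(c)|\det G_I|)$.

*Proof.* Extend $c$ to a basis $c,b_2,\dots,b_d$ of $\Lambda$. We may take $G=(\bar b_2,\dots,\bar b_d)$, which gives the first statement. Replacing each $b_p$ by $\bar b_p$ does not change the determinant in (1), which therefore equals $\ell(c)\det G_I$. Finally, $GG_I^{-1}$ contains an identity matrix, so each of its nonzero minors equals a maximal minor up to sign. ∎

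For $S\subseteq[r]$ let $\Lambda(S)$ be the lattice of vectors of $\Lambda$ supported in $S$. For $S\subseteq S'$, project $\Lambda(S')$ to the rows $S'\setminus S$. Let $\delta(S,S')$ be the largest absolute maximal minor of a basis matrix of this projected lattice, with value $1$ if the lattice is zero. It is a positive integer.

**Lemma 6.** Let $c$ be a circuit with $\ell(c)>0$, and let $\operatorname{supp}c=S_1\subseteq\dots\subseteq S_t$. Then $\prod_{p=2}^t\delta(S_{p-1},S_p)\le1/\ell(c)$.

*Proof.* Put $S_{t+1}=[r]$. Choose a basis of $\Lambda$ adapted to the chain of primitive sublattices $\mathbb Zc=\Lambda(S_1)\subseteq\dots\subseteq\Lambda(S_{t+1})$. The basis vectors added at step $p$ project to a basis of the lattice defining $\delta(S_{p-1},S_p)$. For each $p$ choose rows in $S_p\setminus S_{p-1}$ attaining this value. With these rows the matrix in (1) is block triangular. Its determinant has absolute value $\ell(c)\prod_{p=2}^{t+1}\delta(S_{p-1},S_p)$. ∎

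## 3. A family of circuits with many cores

Sections 3–6 prove Theorem 3. Write $y=\sum\mu_pc^{(p)}$ with at most $d\le r$ nonnegative circuits and $\mu_p>0$. If some term has $\ell(c^{(p)})>0$ and $\mu_p\ge1$, take $g=c^{(p)}$.

We therefore assume that there is no such term. Then $\ell(y)<r$, so by enlarging $C$ we may assume that $r$ exceeds any given absolute constant. Set
$$L=r^{1/33},\quad \lambda=\log_2r,\quad h=4L,\quad u=\lceil y\rceil,\quad k=\Big\lfloor\frac{r}{100L^2\lambda^4}\Big\rfloor .$$
Let $q$ be the power of two in $[h\lambda^2,2h\lambda^2)$. We have $\ell(y)\ge r/L$.

We write $f\lesssim f'$ if $f\le\lambda^Cf'$. Every fixed positive power of $L$ dominates such factors. Note that $q\lesssim L$ and $k\gtrsim L^{31}$.

**Lemma 7.** There are circuits $(c_j)_{j\in X_0}$, not necessarily distinct, with $|X_0|=k$ and
$$\ell(c_j)\ge1/h,\qquad 0\le c_j\le hu,\qquad \sum_{j\in X_0}\lceil c_j/q\rceil\le\lceil u/2\rceil .\tag{2}$$

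*Proof.* The terms with $\ell(c^{(p)})<1/h$ contribute at most $r/h$ to $\ell(y)$. Next,
$$\sum_p\mu_p\sum_{i:y_i>0}c^{(p)}_i/y_i\le r.$$
So the terms whose inner sum exceeds $h$ have total weight at most $r/h$, and they also contribute at most $r/h$. Discard both kinds of term. Since $\ell\le1$ on circuits, the remaining weight is at least $r/(2L)$.

Choose a remaining circuit $c$ with probability proportional to its weight. It satisfies the first two conditions in (2), and $\mathbb Ec\le(2L/r)u$. Draw $2k$ independent copies.

If $u_i\le\lambda^2$, then $\lceil c_i/q\rceil\le1$ and $\Pr[c_i>0]\le2L\lambda^2/r$. The expected number of pairs of copies sharing such a row is at most $8k^2L^2\lambda^4/r\le0.08k$.

If $u_i>\lambda^2$, then $\lceil c_i/q\rceil\le2u_i/\lambda^2$. The sum of these numbers over all copies has mean at most $4kLu_i/r=o(u_i)$. By Chernoff's bound it exceeds $u_i/2$ with probability at most $2^{-\lambda^2/4}$.

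Hence some outcome has at most $k$ such pairs and no such excess. Delete one copy from each pair and keep $k$ of the rest. ∎

Put $E_j=\operatorname{supp}c_j$, and say that $j$ *uses* the rows in $E_j$. For a nonempty sequence $\omega=(j_1,\dots,j_t)$ put $E_\omega=E_{j_1}\cup\dots\cup E_{j_t}$. A sequence $\omega$ with entries in $X\subseteq X_0$ is a *core for $X$* if
$$\delta(E_\omega,E_\omega\cup E_j)=1\qquad\text{for all }j\in X.$$

**Lemma 8.** There is $X\subseteq X_0$ with $|X|\ge k/2$ such that the following hold, where $\nu_i$ is the number of users of row $i$ in $X$.

(a) Every $j\in X$ satisfies $\sum_{i\in E_j}1/\nu_i\le K$, where $K\lesssim L^2$.

(b) There are $\gtrsim L^{31}$ cores for $X$, no two sharing an entry, each of length at most $t_0=\lceil\log_2h\rceil+1$.

*Proof.* Let $H_p$ be the $p$-th harmonic number and put $K=4rH_k/k$. We start with $X=X_0$ and delete elements, always computing $\nu_i$ for the current set.

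To *prune* $X$ is to delete elements violating (a), one at a time, until none remain. Deleting any $j$ lowers $\sum_iH_{\nu_i}$ by $\sum_{i\in E_j}1/\nu_i$, and this potential starts at no more than $rH_k$. So all prunings together delete at most $k/4$ elements.

For a sequence $\omega$, with repetitions allowed, let $\delta(\omega)$ be the product in Lemma 6 for the sets $S_p=E_{j_1}\cup\dots\cup E_{j_p}$. Then $1\le\delta(\omega)\le h$. Appending $j$ multiplies $\delta(\omega)$ by the integer $\delta(E_\omega,E_\omega\cup E_j)$.

For $t=t_0,t_0-1,\dots,1$ do the following.

1. Prune $X$. Let $D_t$ be the maximum of $\delta$ over sequences of length $t+1$ in $X$.
2. Call a sequence of length $t$ *strong* if $\delta(\omega)>D_t/2$. Every strong sequence is a core for $X$.
3. Take a maximal family of strong sequences, no two sharing an entry. If it has at least $k/(4t_0^2)$ members, stop. Otherwise delete all their entries.

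Step 3 deletes at most $k/4$ elements in total, so $|X|\ge k/2$ throughout. After such a deletion no strong sequence remains, and hence $D_{t-1}\le D_t/2$, where $D_0=1$. If the process never stopped, we would have $1\le h2^{-t_0}<1$. So it stops, and then (a) and (b) hold. ∎

Fix this set $X$ and the numbers $\nu_i$. By (2), $\nu_i\le u_i$.

## 4. Splitting circuits over a core

In Sections 4 and 5 fix one of the cores $\omega$ from Lemma 8. Put $E=E_\omega$. Let $c$ be its first circuit, and project along $c$. By Lemma 5 the maximal minors of $G$ are at most $h$.

The next lemma uses a random walk in the spirit of Lovett–Meka [LM] and Bansal–Nagarajan [BN].

**Lemma 9.** Let $R$ be a set of rows outside $\operatorname{supp}c$ of rank $d-1$, and let $x\in\bar W$. The polytope
$$Q=\{v\in\bar W:\ \lfloor x_i\rfloor\le v_i\le\lceil x_i\rceil\ \text{ for } i\in R\}$$
has a vertex $v$ with $\|v-x\|_\infty\le Ch\lambda^{3/2}$. The norm is taken over all $r$ rows.

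*Proof.* We run a martingale in $Q$ from $x$, in phases. Suppose a phase starts in the relative interior of a face of dimension $D\ge1$. The direction space $V$ of this face is cut out of $\bar W$ by $d-1-D$ independent rows from $R$. Complete them to a basis using $D$ more rows from $R$, and use those $D$ rows as Euclidean coordinates on $V$.

In these coordinates the face has diameter at most $\sqrt D$. The inclusion $V\to\mathbb R^r$ has an $r\times D$ matrix $T$. All minors of $T$ are at most $h$ by Lemma 5, because the determinant of the chosen basis is a nonzero integer.

Choose $I\subseteq[r]$ maximising $(4h)^{-|I|}\sqrt{\det T_IT_I^{\mathsf T}}$, where the empty set has value $1$. Cauchy–Binet gives $(4h)^{|I|}\le h2^{D/2}$, so $|I|\le D/4$. By maximality, every row of $T$ is within distance $4h$ of the row span of $T_I$. So every row has norm at most $4h$ as a functional on $\ker T_I$.

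The phase lasts while the smallest face containing the current point has dimension greater than $D/2$. The direction space of that face meets $\ker T_I$ in a subspace of dimension greater than $D/4$. By the tail bound for a random unit vector and a union bound over the rows, this subspace contains a unit vector $\xi$ with $\|T\xi\|_\infty^2\le Ch^2\lambda/D$. Move to one of the two ends of the chord in direction $\xi$, with probabilities that give the step mean zero. Each step lowers the dimension of the face.

Martingale steps are orthogonal, so within a phase their expected squared Euclidean lengths sum to at most $D$. Their expected squared $\ell_\infty^r$-norms therefore sum to at most $Ch^2\lambda$. After at most $\lambda+1$ phases we reach a vertex $v$.

For $p\ge2$, martingale differences $\zeta_t$ satisfy the standard smoothness inequality
$$\mathbb E\Big\|\sum_t\zeta_t\Big\|_p^2\le(p-1)\sum_t\mathbb E\|\zeta_t\|_p^2 .$$
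Take $p=\lambda$, for which $\|\cdot\|_\infty\le\|\cdot\|_p\le2\|\cdot\|_\infty$ on $\mathbb R^r$. This gives $\mathbb E\|v-x\|_\infty^2\le Ch^2\lambda^3$. ∎

**Lemma 10.** There is $\sigma$ with $1\le\sigma\lesssim L$ such that every $j\in X$ has a decomposition $c_j=\sum_{a=1}^qz_{ja}$, with $z_{ja}\in\Lambda$, whose errors $\varepsilon_{ja}=z_{ja}-c_j/q$ satisfy
$$|(\varepsilon_{ja})_i|<1\ \ (i\notin E),\qquad \|\bar\varepsilon_{ja}\|_\infty\le\sigma,\qquad|\tau(\varepsilon_{ja})|\le1 .$$

*Proof.* We first halve an arbitrary $f\in\Lambda(E\cup E_j)$. Choose a minimal $B\subseteq E\setminus\operatorname{supp}c$ such that $R=([r]\setminus E)\cup B$ has rank $d-1$. Apply Lemma 9 to $\bar f/2$ to get a vertex $v$ of $Q$ with $\|v-\bar f/2\|_\infty\lesssim L$.

By minimality of $B$, the polytope $Q$ is the product of an integral box in the rows $B$ and of its projection $Q'$ to the rows outside $E$. Let $\Gamma$ be the projection of $\Lambda(E\cup E_j)$ to the rows outside $E$. Since $f$ vanishes outside $E\cup E_j$, the polytope $Q'$ is the intersection of $\operatorname{span}\Gamma$ with an integral box.

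As $\omega$ is a core, all maximal minors of a basis of $\Gamma$ lie in $\{0,\pm1\}$. Hence the vertices of $Q'$ lie in $\Gamma$. So $v_B$ is integral, and some $z\in\Lambda(E\cup E_j)$ agrees with $v$ outside $E$.

Let $V$ be the space of vectors of $\bar W$ that vanish outside $E$, with coordinates given by the rows $B$. In these coordinates $v-\bar z\in\mathbb Z^B$, and $\overline{\Lambda(E)}=\bar\Lambda\cap V$ has some finite index $p$ in $\mathbb Z^B$. Every coset contains a sum of fewer than $p$ unit vectors. This is Gomory's argument: the partial sums of a shortest representation lie in distinct cosets.

Let $I$ consist of $B$ and a basis of the rows outside $E$. In a basis of $\bar\Lambda$ extending one of $\bar\Lambda\cap V$, the integer matrix $G_I$ is block triangular with a block of determinant $\pm p$. So $|\det G_I|\ge p$. The unit vectors of $V$ are columns of $GG_I^{-1}$, so their entries are at most $h/p$ in absolute value by Lemma 5.

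After changing $z$ by an element of $\Lambda(E)$, we therefore have $\|v-\bar z\|_\infty\le h$. After adding a multiple of $c$, we also have $|\tau(z-f/2)|\le\frac12$. Thus $f=z+(f-z)$, with both parts in $\Lambda(E\cup E_j)$. They differ from $f/2$ by $\pm\varepsilon$, where
$$|\varepsilon_i|\le\tfrac12\ \ (i\notin E),\qquad\|\bar\varepsilon\|_\infty\lesssim L,\qquad|\tau(\varepsilon)|\le\tfrac12.$$

Now halve $c_j$ recursively $\log_2q$ times. Each final error is a combination of halving errors with coefficients $1,\frac12,\frac14,\dots$, whose sum is less than $2$. ∎

We record three consequences. First, $\sum_a\varepsilon_{ja}=0$. Second, $0\le(z_{ja})_i\le\lceil (c_j)_i/q\rceil$ for $i\notin E$. Third, $\bar\varepsilon_{ja}$ vanishes outside $E\cup E_j$.

## 5. Cancelling the errors

**Lemma 11.** Let $Y\subseteq X$ have size $N\ge L^{14}$. There are $J\subseteq Y$ with $|J|\ge N/(C\lambda^2)$ and a map $a:J\to[q]$ such that $\varepsilon=\sum_{j\in J}\varepsilon_{j,a(j)}$ satisfies:

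1. $0\le\tau(\varepsilon)\le1/r$;
2. $|\bar\varepsilon_i|\le1/r$ if $i\in E$ and $\nu_i<L^4$;
3. $|\bar\varepsilon_i|\le\nu_i/(q\lambda^4)$ for every row with $\nu_i\ge L^4$.

*Proof.* Put
$$s=\Big\lfloor\frac N{16C_0q\lambda}\Big\rfloor,\qquad\theta=\frac sN\le\frac1q,\qquad F=\{i\in E:\nu_i\le L^{2.6}\sqrt N\}.$$
By Lemma 8, $|F|\le t_0KL^{2.6}\sqrt N\lesssim L^{4.6}\sqrt N$. For $P\subseteq Y$ write $\varepsilon_a(P)=\sum_{j\in P}\varepsilon_{ja}$. Then
$$\sum_a\varepsilon_a(P)=0\quad\text{for every }P.\tag{3}$$

*Typical sets.* Call $P$ typical if, for all $a$,
$$|\bar\varepsilon_a(P)_i-\theta\bar\varepsilon_a(Y)_i|\le\begin{cases}\lambda^2\sigma\sqrt s&\text{for }i\in E,\\ \lambda^2\sqrt{\nu_i/q}&\text{for }i\notin E\text{ with }\nu_i\ge L^4.\end{cases}$$
Form $P$ by including each element of $Y$ independently with probability $\theta$. The variances are at most $\sigma^2s$ and $\nu_i/q$ respectively. The summands are at most $\sigma$ and $1$ in absolute value, hence at most the square roots of these variance bounds. By Bernstein's inequality each condition fails with probability at most $2e^{-\lambda^2}$. There are at most $qr$ conditions, and $\Pr[|P|=s]\ge1/(N+1)$. So at least half of the $s$-subsets of $Y$ are typical.

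*Signatures.* The signature of $P$ is the list of numbers $\tau(\varepsilon_a(P))$ and $\bar\varepsilon_a(P)_i$, for $a\in[q]$ and $i\in F$, each rounded down to a multiple of $1/(qr)$. Each entry takes at most $r^5=2^{5\lambda}$ values. Moreover,
$$5\lambda q(|F|+1)\lesssim L^{5.6}\sqrt N,\qquad s\gtrsim N/L\ge L^6\sqrt N .$$
So there are at most $2^s$ signatures. Hence at least $\frac12(N/2s)^s$ typical $s$-sets share one signature.

*A sunflower.* For a given $s$-set $P$, at most $2^sr^{s/\lambda}=4^s$ sets $P'$ of size $s$ satisfy $|P'\setminus P|\le s/\lambda$. So we can greedily choose at least
$$(N/16s)^s\ge(C_0q\lambda)^s$$
typical sets with the same signature such that $|P'\setminus P|>s/\lambda$ for any two of them. By the sunflower theorem they include a sunflower $P_1,\dots,P_q$, with common intersection $P_*$. Put $J=\bigcup_b(P_b\setminus P_*)$. Then $|J|\ge qs/\lambda\ge N/(32C_0\lambda^2)$.

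Read indices modulo $q$. For a shift $p$, set $a(j)=a$ for $j\in P_{a+p}\setminus P_*$. By (3) applied to $P_*$, the resulting error is
$$\varepsilon=\sum_a\varepsilon_a(P_{a+p}).$$
By (3) these errors sum to zero over all shifts. Choose a shift with $\tau(\varepsilon)\ge0$.

Subtracting $\sum_a\varepsilon_a(P_1)=0$ and using the common signature gives $\tau(\varepsilon)\le1/r$, and $|\bar\varepsilon_i|\le1/r$ on $F$. This proves 1 and 2, and also 3 for rows in $F$.

For the other rows, subtract $\theta\sum_a\varepsilon_a(Y)=0$ and use typicality. If $i\in E\setminus F$, then
$$|\bar\varepsilon_i|\le q\lambda^2\sigma\sqrt s\lesssim L^{1.5}\sqrt N\le\nu_i/L^{1.1}.$$
If $i\notin E$ and $\nu_i\ge L^4$, then
$$|\bar\varepsilon_i|\le\lambda^2\sqrt{q\nu_i}\lesssim\nu_i/L^{1.5}.$$
Since $q\lambda^4\lesssim L$, both bounds imply 3. ∎

**Proposition 12.** For every $X'\subseteq X$ there are a *leftover* set $Y\subseteq X'$ with $|Y|<L^{14}$ and a vector $z\in\Lambda$ such that, with $x=\frac1q\sum_{j\in X'\setminus Y}c_j$:

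(a) $\ell(z)\ge\ell(x)$;

(b) $z\le\sum_{j\in X'}\lceil c_j/q\rceil+u/10$;

(c) $z_i\ge0$ if $i\notin E_\omega$ or $\nu_i<L^4$;

(d) $z_i\ge x_i-\nu_i/(100q)$ if $\nu_i\ge L^4$.

*Proof.* Apply Lemma 11 to $X'$, remove $J$, and repeat until fewer than $L^{14}$ elements remain. This takes $O(\lambda^3)$ rounds. Let $z$ be the sum of all the selected vectors $z_{j,a(j)}$. Adding the errors gives $z=x+\bar\varepsilon+\tau c$, where $0\le\tau\le1/(100h)$ and
$$|\bar\varepsilon_i|\le\frac1{100}\quad(i\in E,\ \nu_i<L^4),\qquad|\bar\varepsilon_i|\le\frac{\nu_i}{100q}\quad(\nu_i\ge L^4).$$
This gives (a) and (d).

Outside $E$, statements (b) and (c) follow from $0\le(z_{ja})_i\le\lceil(c_j)_i/q\rceil$. On $E$, statement (b) follows from $1\le\nu_i\le u_i$ and $c\le hu$. Finally, if $i\in E$ and $\nu_i<L^4$, then the integer $z_i$ is at least $-1/100$, which gives (c). ∎

## 6. Two cores: proof of Theorem 3

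A random partition gives $X=X_1\sqcup X_2$ with the following properties. Each part has at least $k/8$ elements. Each part contains at least $\nu_i/4$ users of every row with $\nu_i\ge L^4$.

For each core $\omega$ from Lemma 8, apply Proposition 12 to $X_1$ and to $X_2$, and fix the outcomes. Let $Y_\omega$ be the union of the two leftover sets, so that $|Y_\omega|<2L^{14}$.

Say that $\omega$ *drains* a row $i$ with $\nu_i\ge1$ if at least $\nu_i/8$ of its users lie in $Y_\omega$. Such a row has at most $16L^{14}$ users. The number of rows drained by $\omega$ is at most
$$8\sum_{j\in Y_\omega}\sum_{i\in E_j}\frac1{\nu_i}\le16KL^{14}.$$
So at most $256KL^{28}\lesssim L^{30}$ elements of $X$ use a row drained by $\omega$.

Draw an arc $\omega\to\omega'$ if $\omega$ drains a row of $E_{\omega'}$. The cores share no entries, so all out-degrees are $\lesssim L^{30}$. There are $\gtrsim L^{31}$ cores. Hence some two cores $\omega_1,\omega_2$ have no arc between them in either direction.

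For $t=1,2$ let $z^t$ and $x^t$ be the vectors obtained from $\omega_t$ and $X_t$. Put $g=z^1+z^2\in\Lambda$. We check the three required properties using Proposition 12.

*The upper bound.* By (b) and (2), $g_i\le\lceil u_i/2\rceil+u_i/5<u_i+1$. Since $g$ is integral, $g\le u$.

*The lower bound.* By (c), $g_i\ge0$ unless $\nu_i\ge L^4$ and $i\in E_{\omega_1}\cup E_{\omega_2}$. By symmetry suppose that $\nu_i\ge L^4$ and $i\in E_{\omega_1}$. This row has at least $\nu_i/4$ users in $X_2$, and $\omega_2$ does not drain it. So $x^2_i\ge\nu_i/(8q)$. By (d),
$$g_i\ge\frac{\nu_i}{8q}-\frac{2\nu_i}{100q}>0 .$$

*Positivity of $\ell$.* Since $|X_t|\ge k/8>L^{14}$, each $x^t$ is a nonempty sum. So (a) gives $\ell(g)>0$.

This proves Theorem 3. ∎

## 7. Proximity and integrality gaps

Changing the signs of rows does not change $\Delta^\ell(A)$. So Theorem 3 has the following form for arbitrary $y$, where $a_i$ denotes row $i$ of $A$. If $\ell(y)>Cr^{32/33}\Delta^\ell(A)$, then some $g\in\mathbb Z^d$ with $\ell(g)>0$ satisfies
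$$(a_ig)(a_iy)\ge0\quad\text{and}\quad|a_ig|\le\lceil|a_iy|\rceil\qquad\text{for all }i.\tag{4}$$

Suppose that $y=x-z$ with $z$ integral, and that $g$ satisfies (4). Then $z+g$ satisfies every inequality $a_i\xi\le b_i$, with $b_i\in\mathbb Z$, that both $x$ and $z$ satisfy. Indeed, either $a_ig\le0$, or $a_i(z+g)\le\lceil a_ix\rceil\le b_i$. This is where the integrality of $b$ is used.

**Proof of Theorem 1.** Fix $d$ independent constraints that are tight at $x^*$. Let $z^*$ be any optimal integer solution minimising their total slack, and put $y=x^*-z^*$.

Suppose that a nonzero integer vector $g$ satisfies (4). Then $z^*+g$ is feasible. Every constraint tight at $x^*$ has $a_iy\ge0$, and hence $a_ig\ge0$. So $x^*-\eta g$ is feasible for small $\eta>0$, which gives $w\cdot g\ge0$. Thus $z^*+g$ is optimal and has smaller total slack, a contradiction.

So no such $g$ exists. Apply Theorem 3 to $\pm\ell$. ∎

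**Proof of Theorem 2.** We may assume $n>m$. Parametrise the integer solutions of $Mx=b$ using a basis matrix $A$ of $\Lambda=\ker M\cap\mathbb Z^n$. Up to sign, the maximal minors of $A$ are the complementary minors of $M$ divided by their greatest common divisor. So $\Delta^\ell\le\Delta$ when $\ell$ is a coordinate, and $\Delta^\ell\le\Delta\|w\|_1$ when $\ell(x)=w\cdot x$. There are at most $2n$ inequalities, even with upper bounds. So Theorem 1 gives the bound $Cn^{32/33}\Delta$.

Now suppose there are no upper bounds, and fix a basis of $x^*$. Among the optimal integer solutions minimising the sum of the nonbasic variables, let $z^*$ be lexicographically least. Then:
$$\text{there is no nonzero }g\in\Lambda\text{ with }z^*\pm g\ge0.\tag{5}$$
Let $U$ be the set of nonbasic variables that are positive in $z^*$, and put $t=|U|$. If $t=0$ then $z^*=x^*$, so assume $t\ge1$. Delete all other nonbasic variables. The proof of Theorem 1 applies to $z^*$ in this smaller program, with $r=m+t$ and $d=t$. It remains to bound $t$.

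*(a)* We use the sparsity argument of [ADEOW]. Let $S=\operatorname{supp}z^*$. The lattice $\Lambda(S)$ has rank $e\ge|S|-m$. Its maximal minors are at most $\Delta$, by a block triangular decomposition as in Lemma 6. So $\det\Lambda(S)\le2^{|S|/2}\Delta$ by Cauchy–Binet.

By (5), $\Lambda(S)$ has no nonzero point in $(-2,2)^S$. Every central section of the unit cube has volume at least $1$ by Vaaler's theorem [V]. So Minkowski's theorem gives $2^e\le\det\Lambda(S)$. Hence $t\le|S|\le2m+2\log_2\Delta$, which proves (a).

*(b)* Let $\ell$ be the objective, scaled so that $\Delta^\ell=1$ in the smaller program. (If it vanishes on $\Lambda$, the gap is zero.) Put $y=x^*-z^*$. We may assume $\ell(y)\ge1$. We show that $t=O(m\log 2m)$, by a pigeonhole argument in the style of [ES].

Write $y$ as a sign-compatible combination of at most $r$ circuits. All coefficients are less than $1$, because no nonzero lattice vector satisfies (4). Some term $\mu c$ has $\mu\ell(c)\ge1/r$. As $\mu<1$ and $\ell(c)\le1$, both factors are at least $1/r$. In particular,
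$$z^*+\tau c\ge0\qquad\text{for }0\le\tau\le1/r.$$

Project along $c$. A circuit of $\ker M$ has at most $m+1$ nonzero entries, so $U'=U\setminus\operatorname{supp}c$ has at least $t-m-1$ elements. The rows in $U'$ are independent. Extend them to a set $I$ of $d-1$ independent rows outside $\operatorname{supp}c$. Exactly $m+1$ rows lie outside $I$.

For $P\subseteq U'$ let $v_P\in\bar W$ be the vector whose restriction to $I$ is the indicator of $P$. By Lemma 5, $\|v_P\|_\infty\le r^2$, and the vectors $v_P$ lie in at most $|\det G_I|\le r$ cosets of $\bar\Lambda$. Take the most popular coset and a member $v_{P_0}$ of it. For each $v_P$ in this coset choose $\tau_P\in[0,1)$ with $v_P-v_{P_0}+\tau_Pc\in\Lambda$.

Suppose that $2^{t-m-1}>r^2(2r^2+1)^{m+1}$. Then two different sets $P,P'$ in this coset have the same $\lfloor r\tau_P\rfloor$ and the same $\lfloor(v_P)_i\rfloor$ for all $i\notin I$. Ordering them suitably gives
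$$0\ne g=v_P-v_{P'}+\tau c\in\Lambda,\qquad0\le\tau<1/r .$$
On $U'$ we have $z^*_i\ge1$ and $g_i\ge-1$. On every other row, the integer $z^*_i+g_i$ exceeds $z^*_i+\tau c_i-1\ge-1$. So $z^*+g\ge0$.

Optimality of $z^*$ forces $\tau=0$. Then the same argument gives $z^*-g\ge0$, contradicting (5).

Thus $2^{t-m-1}\le r^2(2r^2+1)^{m+1}$ with $r=m+t$, so $r=O(m\log2m)$. The gap is at most $C(m\log2m)^{32/33}\Delta\|w\|_1$. Since $32/33<0.97$, this proves (b). ∎

**Proof of Corollary 4.** (a) Let $f$ be a Graver element with $|f_i|>2Cn^{32/33}\Delta$, where $C\ge1$ is the constant of Theorem 3. Apply that theorem to $y=f/2$ and $\ell(x)=\pm x_i$. We obtain a nonzero integer kernel vector $g$, sign-compatible with $f$, with $|g|\le|f|$ and $|g_i|<|f_i|$. This contradicts the minimality of $f$.

(b) Take a minimal subsystem with no integer solution, and one of its inequalities $a_ix\le b_i$. Among the integer solutions of the other inequalities of this subsystem, choose $z$ minimising $a_iz$. Then $a_iz>b_i$.

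Suppose a point $x$ of the polyhedron had $a_i(z-x)>Cr^{32/33}\Delta_d(A)$. Theorem 3 with $\ell=-a_i$ and $y=x-z$ would give another such solution $z+g$ with $a_i(z+g)<a_iz$. This is impossible, so throughout the polyhedron
$$b_i-Cr^{32/33}\Delta_d(A)<a_ix\le b_i.\qquad∎$$

## References

- [AAJO] I. Aliev, G. Averkov, W. Jones, T. Oertel, *Optimal proximity bound and product function estimates in integer linear programming*, arXiv:2606.13579.
- [ADEOW] I. Aliev, J. De Loera, F. Eisenbrand, T. Oertel, R. Weismantel, *The support of integer optimal solutions*, SIAM J. Optim. 28 (2018).
- [AHO] I. Aliev, M. Henk, T. Oertel, *Integrality gaps of integer knapsack problems*, arXiv:1611.03768.
- [ALWZ] R. Alweiss, S. Lovett, K. Wu, J. Zhang, *Improved bounds for the sunflower lemma*, Ann. of Math. 194 (2021).
- [BCW] T. Bell, S. Chueluecha, L. Warnke, *Note on sunflowers*, Discrete Math. 344 (2021), arXiv:2009.09327.
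- [BN] N. Bansal, V. Nagarajan, *Approximation-friendly discrepancy rounding*, IPCO 2016.
- [CGST] W. Cook, A. Gerards, A. Schrijver, É. Tardos, *Sensitivity theorems in integer linear programming*, Math. Program. 34 (1986), 251–264.
- [CKPW] M. Celaya, S. Kuhlmann, J. Paat, R. Weismantel, *Proximity and flatness bounds for linear integer optimization*, arXiv:2211.14941.
- [ErS] P. Erdős, A. Sárközy, *Arithmetic progressions in subset sums*, Discrete Math. 102 (1992).
- [ES] F. Eisenbrand, G. Shmonin, *Carathéodory bounds for integer cones*, Oper. Res. Lett. 34 (2006).
- [EW] F. Eisenbrand, R. Weismantel, *Proximity results and faster algorithms for integer programming using the Steinitz lemma*, ACM Trans. Algorithms 16 (2020).
- [KX] S. Kuhlmann, L. Xu, *Sharp proximity bounds for integer programs with few rows*, arXiv:2611.14052.
- [LM] S. Lovett, R. Meka, *Constructive discrepancy minimization by walking on the edges*, SIAM J. Comput. 44 (2015).
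- [LPSX] J. Lee, J. Paat, I. Stallknecht, L. Xu, *Improving proximity bounds using sparsity*, arXiv:2001.04659.
- [PWW] J. Paat, R. Weismantel, S. Weltge, *Distances between optimal solutions of mixed-integer programs*, Math. Program. 179 (2020), arXiv:1801.08751.
- [V] J. Vaaler, *A geometric inequality with applications to linear forms*, Pacific J. Math. 83 (1979).
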